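\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\qed{\hfill\rule{.2cm}{.2cm}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\1{{\mathbf 1}}
\def\o{\omega}
\def\la{\lambda}
\def\La{\Lambda}
\def\ka{\kappa}
\def\CC{\mathcal C}
\def\DD{\mathcal D}
\def\EE{\mathcal E}
\def\GG{\mathcal G}
\def\LL{\mathcal L}
\def\bp{{\mathbf p}}
\def\bq{{\mathbf q}}
\def\bb{{\mathbf b}}
\def\ls{\lesssim}
\def\Res{{\rm Res}}
\newcommand{\head}[1]{\vskip.3cm\noindent{\bf #1}:}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\title{The optimal rate in the quenched invariance principle for random walks on percolation clusters of dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
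For almost every supercritical percolation configuration in $\Z^d$, $d\geq3$, we couple the random walk on the infinite cluster with a Brownian motion so that the error up to time $t$ is $(\log t)^{\gamma+o(1)}$, where $\gamma=(2d-1)/(2d-2)$. No coupling achieves a smaller exponent.
\end{abstract}

\section{Introduction}

Fix $d\geq3$ and $p\in(p_c,1)$. Let $Q$ be the law of the configuration $\o$ in which the edges of $\Z^d$ are open independently with probability $p$. We write $\CC=\CC(\o)$ for the infinite cluster, $Q_0$ for $Q$ conditioned on $0\in\CC$, and $n(x)$ for the number of open edges at $x$. Under $P^\o_x$, the process $X$ starts at $x$ and has generator
\[
\LL f(x)=\frac1{n(x)}\sum_{y\sim x}\o(x,y)\,(f(y)-f(x)).
\]

The quenched invariance principle says that, for $Q_0$ almost every $\o$, the process $\eps X(\cdot/\eps^2)$ converges in law to $\sigma B$, where $B$ is a standard Brownian motion and $\sigma>0$ is deterministic. It is due to Sidoravicius and Sznitman \cite{SS} for $d\geq4$, and to Mathieu and Piatnitski \cite{MP} and Berger and Biskup \cite{BB} for $d\geq2$.

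We ask how close $X$ and $\sigma B$ can be kept on one probability space. For the walk on the full lattice, the answer is the logarithmic rate of Koml\'os, Major and Tusn\'ady \cite{KMT}. On the cluster, quantitative homogenization was developed by Armstrong and Dario \cite{AD}, Dario \cite{Da} and Gu \cite{Gu}. Dario and Gu \cite{DG} proved a quantitative local limit theorem and raised the question of adapting \cite{KMT}. The closest earlier result is that of Gu, Su and Xu \cite{GSX}. They couple the variable speed walk with a Brownian motion with mean error $t^{1/3+o(1)}$, and they suggest $\log t$ as a candidate for the optimal rate. We show that the optimal rate for $X$ is a larger power of $\log t$, which depends on the dimension.

\begin{theo}\label{theo}
Let $d\geq3$, $p_c<p<1$ and
\[
\gamma=\frac{2d-1}{2d-2}\,.
\]
There are constants $c,C>0$ such that the following holds for $Q_0$ almost every $\o$.

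(a) There is a coupling of $X$, under $P^\o_0$, with a standard Brownian motion $B$ such that, almost surely, for all large $t$,
\[
\sup_{s\leq t}|X(s)-\sigma B(s)|\leq(\log t)^{\gamma}(\log\log t)^{C}.
\]

(b) Under every such coupling, almost surely, for all large $t$,
\[
\sup_{s\leq t}|X(s)-\sigma B(s)|\geq c\,(\log t)^{\gamma}.
\]
\end{theo}

Part (a) contains the quenched invariance principle for $d\geq3$. We do not know whether the factor $(\log\log t)^C$ can be removed. The proof of (a) uses transience and does not cover $d=2$.

The exponent comes from traps. Put $L=\log t$. By time $t$ the walk has met a room of surface $L$ and volume $L^{d/(d-1)}$, reached through a corridor of length $L$. The mean exit time of such a trap is $L^{2\gamma}$, and the walk occasionally stays $L$ times longer. Brownian motion cannot imitate this pause with an error much below $L^\gamma$.

The proof of (a) has three ingredients. First, Talagrand's convex distance inequality \cite{Ta} lets an exceptional configuration borrow its harmonic coordinates from typical ones, with an error of squared $\ell^2$ norm about $L$. Second, we observe the path through Gaussian noise of decreasing size, and drive the observations of $X$ and $B$ by the same innovations. This is Eldan's stochastic localization \cite{El}, in the form given by El Alaoui and Montanari \cite{EM}. Couplings of two localization processes appear in \cite{AXY,KL}. The coupling error is then expressed through posterior means, which we estimate by homogenization. Third, a corridor is a shortcut for a fast moving walk, and this can displace a posterior mean by much more than $L^\gamma$. We therefore first move each fast passage through a defect to a nearby, much more likely, path. The heat kernel estimates needed for this step use the methods of Davies \cite{Dav} and Nash \cite{Na}.

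{\it Note on the constants:} $c,C>0$ and $\vartheta\in(0,1)$ may change from line to line. They depend on $d$, $p$ and the exponent $A$ below.

\section{Proof of the theorem}

Let $T$ be a large power of $2$, and set
\[
L=\log T,\qquad \ell=\log L,\qquad r=L^\gamma,\qquad V=L^{d/(d-1)}=r^2/L .
\]
A quantity is {\it negligible} if it is $O(T^{-A})$, where $A$ can be taken as large as we wish. The letter $\eps$ now stands for any quantity that is $O(e^{-c\ell^2})$.

We work in a cube $U$ of side $\rho\in[L^4,T]$ centered in $[-T,T]^d$, and put $\ka=(\log\rho)^{C_0}$ with $C_0$ large. We write $x\ls y$ for $x\leq\ka^Cy$. We also put $M=\ka^a$. The exponent $a$ is chosen last, and the exponents hidden in $\ls$ do not depend on it.

For an edge $e$, $\nabla_ef$ and $\bar f_e$ are the difference and the mean of $f$ at its ends, and $a_e$ indicates that $e$ is an open edge of $\CC$. Let $\langle f,g\rangle=\sum_\CC nfg$, with norm $\|\cdot\|$, and $\EE(f,g)=\sum_ea_e\nabla_ef\nabla_eg$. Let $p_t(x,y)=P^\o_x[X(t)=y]/n(y)$.

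\subsection{Known estimates}

\head{Heat kernel} by Lemma 1.1 of \cite{Ba}, in every configuration and for $t\geq1$,
\begin{equation}\label{CV}
p_t(x,y)\leq C\exp\Big(-\frac{c|x-y|^2}{t+|x-y|}\Big),\qquad p_t(x,x)\geq c\,t^{-d}.
\end{equation}
By Theorem 1 of \cite{Ba}, there are variables $S_x$ with stretched exponential tails such that
\begin{equation}\label{Barlow}
p_t(x,y)\leq Ct^{-d/2}e^{-c|x-y|^2/t}\qquad\hbox{for }x,y\in\CC,\ t\geq S_x\vee|x-y|_1 .
\end{equation}
Below, the walk always runs in a part of $U$ that it leaves with negligible probability. By (\ref{CV}) this remains true after multiplication by the exponential weights we use. So we kill or reflect the walk at the boundary of $2U$, and cut off test functions there, without further comment.

\head{Renormalization} tile $\Z^d$ by boxes of side $\ka$. A box is {\it good} if, once enlarged by the factor $5/4$, it has a unique crossing cluster, which crosses all its sub-boxes of side $\ka/20$ and absorbs all its open paths of that diameter. A box is bad with probability at most $Ce^{-c\ka}$, see \cite{PP,AP}. The diameter of a finite cluster has an exponential tail \cite{Gr}.

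We also use Proposition 3.1 of \cite{AP}. Suppose that $x$ and $y$ are connected, and take a path of boxes from $x$ to $y$. Then $x$ and $y$ are connected within the enlargements of these boxes, of the $*$-connected clusters of bad boxes that meet them, and of the neighbors of those clusters.

\head{The corrector} write $Y=O_s(y)$ if $Q[\exp(|Y/Cy|^s)]\leq2$ for some $s>0$. Let $\chi^\o$ be the corrector, so that $\phi^\o(x)=x+\chi^\o(x)$ is harmonic on $\CC$. For $d\geq3$, Theorem 1 of \cite{Da} gives $(\chi^\o(x)-\chi^\o(y))\1_{x,y\in\CC}=O_s(1)$. Extend $\chi^\o$ to $\Z^d$ by its value at a nearest point of $\CC$, and make it vanish at the center of $U$. The flux $J^\o_e=a_e\nabla_e\phi^\o$ is divergence free.

Let $g_t$ be the heat kernel of $\Z^d$. By Proposition 1.1 of \cite{Gu}, there is $\bar a>0$ such that each field $f(x)=J^\o_{(x,x+e_j)}\cdot e_i-\bar a\delta_{ij}$ satisfies
\[
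g_t*f=O_s((1+t)^{-d/4}).
\]
The same holds for $f=n\1_\CC-\bar n$, where $\bar n=Q[n(0)\1_{0\in\CC}]$. Indeed, $n\1_\CC$ is a telescoping sum of $2^j$-local fields, non-zero with probability $O(e^{-c2^j})$, and the Marcinkiewicz--Zygmund inequality applies to each of them.

Since $d\geq3$, the integral $\int_0^\infty\nabla g_{t/2}*g_{t/2}*f\,dt$ is $O_s(1)$, and its divergence is $-f$. Hence there is a field $F^\o=O_s(1)$ such that, for all these $f$ and all finitely supported $w$,
\begin{equation}\label{flux}
\Big|\sum wf\Big|\leq\sum F^\o|\nabla w| .
\end{equation}
We set $\sigma^2=2\bar a/\bar n$. Part (a) shows that this is the constant of the introduction. Let $\Gamma_t$ be the density of $\sigma B(t)$ divided by $\bar n$.

\subsection{Approximate harmonic coordinates}

\begin{lm}\label{structure}
Outside a negligible set of configurations, the following objects exist on $3U$.

(a) Connected, pairwise non-adjacent sets $H_i$, with union $H$, and weights $\nu_i\geq1$ with $\sum\nu_i\ls L$. The diameter of $H_i$ and its number of boundary edges are $\ls\nu_i$, and its volume is $\ls\nu_i^{d/(d-1)}$. Each point of $\CC\cap H_i$ is joined to $\CC\setminus H$ by an open path of length $\ls\nu_i$. Each point outside $H$ is within distance $\ls1$ of $\CC$.

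(b) For each function $v$ on $\CC$, a function $\tilde v$ on the lattice that equals $v$ on $\CC\setminus H$. At $x$, the quantities $|\tilde v|$ and $|\nabla\tilde v|$ are $\ls$ the averages of $|v|\1_\CC$ and $a_e|\nabla_ev|$ over the ball of radius $C(\ka+{\rm dist}(x,H^c))$ around $x$.

(c) A map $\phi$ and non-negative fields $\Phi,E,E_0$ with $1+|\phi(x)-x|+|\nabla\phi|\leq\Phi\ls1$, with $E\ls\1_H+E_0\ls1$ and with $\sum E_0^2\ls L$. The average of $\Phi^{10}$ on each sub-cube of side $\rho/L$ is at most $\ell^C$. For every $w$ supported in $2U$,
\begin{align}
\Big|\sum_ea_e\nabla_e\phi\,\nabla_ew\Big|&\leq\sum E|\nabla w|,\label{S1}\\
\Big|\sum_ea_e\nabla_e\phi\otimes\nabla_e\phi\;\bar w_e-\bar a\,{\rm Id}\sum w\Big|+\Big|\langle1,w\rangle-\bar n\sum w\Big|&\leq C\sum\big(\Phi^2|\nabla w|+\Phi E|w|\big).\label{S2}
\end{align}
\end{lm}

{\it Proof}: let $\Phi^\o$ be a local maximum of $1+|\chi^\o|+|\nabla\phi^\o|+F^\o$. For $C_0$ large, there is a compact set $\mathcal A$ with $Q(\mathcal A)\geq1/2$ on which the following hold in $3U$: all boxes are good, finite clusters have diameter at most $\ka$, $\Phi^\o\leq\ka$, and $\Phi^\o$ satisfies the bound on averages in (c).

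Talagrand's convex distance inequality \cite{Ta} states that, outside a set of configurations $\o$ of probability $e^{-u/4}/Q(\mathcal A)$, there is a probability $\mathbf P$ on $\mathcal A$ with
\[
\sum_eP_e^2\leq u,\qquad P_e=\mathbf P[\o':\o'(e)\neq\o(e)] .
\]
Take $u=CL$. We may also assume that the finite clusters of $\o$ meeting $3U$ have diameter at most $CL$. Each bad box of $\o$ differs from its counterpart in every $\o'\in\mathcal A$, so $\sum P_e\geq1$ over its enlargement. Hence $\o$ has $\ls L$ bad boxes in $3U$.

\head{The sets $H_i$} call $x$ {\it regular} if, for all $s\geq\ka$, at most $c_0(s/\ka)^{d-1}$ of these bad boxes lie within distance $s$ of $x$. Here $c_0$ is a small constant. By Vitali's lemma, the other points are covered by the five-fold enlargements of disjoint balls, each of radius $s$ and containing more than $c_0(s/\ka)^{d-1}$ bad boxes. Let $H$ be the union of the ten-fold enlargements, $H_i$ its components, and $\nu_i$ the number of bad boxes in $H_i$. The bounds on diameter, boundary and volume follow.

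\head{Medians} give each good box the value of $v$ at a vertex of its crossing cluster, and give each bad box the value $0$. Let $v_S$ be the median of these values in a cube $S$. Let $S,S'$ be cubes of comparable side $s\geq\ka$, within distance $Cs$ of the same regular point. Join each box of $S$ to each box of $S'$ by changing one coordinate at a time. A given box lies on a fraction $O((s/\ka)^{1-d})$ of these paths, so $99\%$ of the paths contain only good boxes. A quarter of the paths start above $v_S$ and end below $v_{S'}$, and the same holds with the inequalities reversed. Markov's inequality gives
\begin{equation}\label{median}
|v_S-v_{S'}|\ls s\times\big(\hbox{average of }\o(e)|\nabla_ev|\hbox{ over }CS\big).
\end{equation}
Apply this, along growing cubes, to the indicator of the crossing cluster at a regular point. That cluster must have diameter larger than $CL$, so it is infinite.

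To get (b), extend $v$ by $0$ off $\CC$. Outside $\CC\setminus H$, define $\tilde v$ by gluing the medians with a Whitney partition of unity at scale $\ka+{\rm dist}(x,H^c)$. For the exit path in (a), follow a path of $\ls\nu_i$ boxes inside $H_i$ to an extreme point of $H_i$, continue for $10$ more boxes, and apply the proposition of \cite{AP}.

\head{The coordinates} let $\phi,J,N,\Phi$ be the $\mathbf P$-averages of $\phi^{\o'}$, $J^{\o'}$, $n\1_{\CC(\o')}$, $\Phi^{\o'}$. Then $J$ is divergence free, and (\ref{flux}) holds for $J$ and $N$ with $\Phi$ in place of $F^\o$. Let $E$ be a local maximum of $|a_e\nabla_e\phi-J_e|+|n\1_\CC-N|$. Off $H$, membership in the infinite cluster is decided within distance $2\ka$, both in $\o$ and in $\o'$. So there $E\ls E_0$, where $E_0(x)$ is the sum of the $P_e$ within distance $3\ka$ of $x$.

Now (\ref{S1}) is clear. For (\ref{S2}), replace $a_e\nabla_e\phi$ by $J_e$, write $\phi=x+\chi$, and use $\sum J_e\nabla_e\chi\,\bar w_e=-\sum J_e\bar\chi_e\nabla_ew$ together with (\ref{flux}). \qed

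\vskip.3cm
By Borel--Cantelli, we may assume the conclusion for all large $T$ and all the polynomially many cubes that we use. The {\it defect mass} of a set $S$ is
\[
\nu(S)=\sum_SE_0^2+\sum_{i:\,H_i\cap S\neq\emptyset}\nu_i\ls L .
\]
For $v$ defined on $\CC$, in sums over the lattice $|v|$ will mean $|v|\1_\CC+|\tilde v|$, and similarly for $|\nabla v|$. Sums over $H$ include the adjacent edges. By the maximal inequality, $\sum|v|^2\ls\|v\|^2$ and $\sum|\nabla v|^2\ls\EE(v,v)$. The same holds with weights that vary slowly on the scale of the $H_i$.

Since $2\gamma=1+d/(d-1)$, the exit paths give
\begin{equation}\label{hull}
\sum_{H_i}|v|^2\ls\nu_i^{2\gamma}\sum_{H_i}|\nabla v|^2+|H_i|\max_{{\rm dist}(x,H_i)\leq1}\tilde v(x)^2 .
\end{equation}
As $d\geq3$, we have $\max\tilde v^2\ls\EE(v,v)$ for finitely supported $v$.

\head{Integration by parts} let $b$ be a smooth vector field, evaluated at $\phi$. In $\sum_ea_e\nabla_e\phi\cdot\bar b_e\,\nabla_eu$, use the identity $\bar b\nabla u=\nabla(bu)-\bar u\nabla b$. Apply (\ref{S1}) to the first part. In the second part, expand $\nabla_eb$ by the trapezoidal rule and apply (\ref{S2}) to $w=u\,\partial b$. This gives
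\begin{multline}\label{ibp}
\Big|\sum_ea_e\nabla_e\phi\cdot\bar b_e\nabla_eu+\frac{\sigma^2}2\langle{\rm div}\,b,u\rangle\Big|\\
\leq C\sum\Phi^4\Big(E|\nabla(bu)|+|\nabla w|+E|w|+|\partial^2b||\nabla u|+|\partial^3b||u|\Big),
\end{multline}
where the derivatives of $b$ are maximized over a ball of radius $\ls1$.

For $\la\in\R^d$ define
\begin{gather*}
A_\la=-e^{-\la\cdot\phi}\LL e^{\la\cdot\phi}+\tfrac{\sigma^2}2|\la|^2,\qquad\bar\LL_\la=\tfrac{\sigma^2}2\Delta+\sigma^2\la\cdot\partial,\\
\Res(h,v)=\langle A_\la(h\circ\phi)+(\bar\LL_\la h)\circ\phi,\,v\rangle .
\end{gather*}
Suppose that $R^j|\partial^jh|\leq h^*(x)$ for $j\leq4$ within distance $\ls1$ of $x$, and that $\La=|\la|+1/R$ is smaller than a large negative power of $\ka$. Take $b=\partial(e^{\la\cdot x}h)$ and $u=e^{-\la\cdot\phi}v$ in (\ref{ibp}). The exponentials cancel in $bu$ and in $w$, and we obtain
\begin{equation}\label{res}
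|\Res(h,v)|\leq C\sum\Phi^5h^*\Big(\La^2|\nabla v|+\La^2(R^{-1}+\La^2)|v|+\La E\,(|\nabla v|+\La|v|)\Big).
\end{equation}
This holds for $v$ defined on the lattice. It also holds, with $\ls$, for $v$ defined on $\CC$, since replacing $v$ by $\tilde v$ only changes terms on $H$; there we read $E$ as $1$.

Finally we recall Davies' identity
\begin{equation}\label{davies}
\EE(e^\psi w,e^{-\psi}w)=\EE(w,w)-\sum_{e=\{x,x'\}}a_e(2\cosh\nabla_e\psi-2)\,w(x)w(x').
\end{equation}

\subsection{Heat kernel bounds with the exact Gaussian rate}

For points $x,y$ and a time $t$, put
\begin{equation}\label{theta}
D=|x-y|+\sqrt t+r,\qquad\theta=\frac Dt\,\nu\big(B(x,MD)\big)^\gamma+\frac{D^3}{t^2}\,.
\end{equation}
If $D^2\ls Lt$, then $\theta\ls rD/t$ and $D/t\ls L/r$, which is a negative power of $L$.

\begin{lm}\label{rough}
Let $x,y\in\CC\cap U$, $t\leq L^3$, $D^2\ls Lt$ and $\rho\leq L^C$. Then
\[
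\Big|\log\frac{p_t(x,y)}{\Gamma_t(y-x)}\Big|\ls1+\theta .
\]
With probability $1-\eps$, the bridge of $X$ from $x$ to $y$ in time $t$ stays within distance $\ls\sqrt{t(1+\theta)}$ of the straight line run at constant speed.
\end{lm}

{\it Proof}: write $\nu$ for the mass in (\ref{theta}).

\head{Upper bound} let $S$ be a ball of radius $\ls D$ around $x$, and let $|\la|\leq\La$ with $D/t\leq\La\ls D/t$. We claim that the kernel killed outside $S$ satisfies, for all $s$,
\begin{equation}\label{upper}
p^S_s(x',y')\leq\exp\Big(\ka^C(1+\theta)-\la\cdot(y'-x')+\tfrac{\sigma^2}2|\la|^2s\Big).
\end{equation}
Cut $S$ into cells $z$ of side $1/\La$. Let $z^+$ be the three-fold enlargement of $z$, and put $\epsilon_z=\La(1+\nu(z^+))^\gamma$. Suppose that $\epsilon_z\leq\ka^{-C}$. Then
\begin{equation}\label{cell}
|\la|^2\sum_z\big(|w||\nabla w|+E|w|^2\big)\ls\epsilon_z\sum_{z^+\cap\CC}\big(a_e|\nabla w|^2+|\la|^2w^2\big).
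\end{equation}
For $E_0$ this follows from Cauchy--Schwarz and the inequality $\|\tilde w\|_4^2\leq C\|\tilde w\|_2\|\nabla\tilde w\|_2$, localized to $z$. For $\1_H$ it follows from (\ref{hull}).

Let $\hat\la=\la/|\la|$. Choose $k:\R\to(0,1]$ with $|k'|\leq\La k$, such that $k\geq\min(1,\ka^{C'}\epsilon_z)$ on the projection $\hat\la\cdot z^+$ of every cell. There are $\ls\La D$ slabs of cells orthogonal to $\la$. So we can arrange that, over the projection of $S$,
\[
\La\int k\ls\La^2D+\La\nu^\gamma\ls\theta .
\]
Let $\Theta'=(1-3k)_+$, $\psi=|\la|\Theta(\hat\la\cdot\phi)$ and $W=(1-2k(\hat\la\cdot\phi))_+$. The oscillation of $\psi-\la\cdot x$ on $S$ is $\ls1+\theta$. Also $(\nabla_e\psi)^2\leq(\la\cdot\nabla_e\phi)^2W$ at both ends of $e$.

Apply (\ref{S2}) to $W\tilde w^2$. The sum in (\ref{davies}) is at most $\frac{\sigma^2}2|\la|^2\langle W,w^2\rangle$, plus errors on the cells where $W$ does not vanish. By (\ref{cell}), for $C'$ large these errors are at most $\EE(w,w)+\frac{\sigma^2}2|\la|^2\langle1-W,w^2\rangle$. Hence the semigroup conjugated by $e^\psi$ has norm at most $e^{\sigma^2|\la|^2s/2}$, which gives (\ref{upper}).

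Take $S=B(x,\ka D)$ and $\la=(y-x)/\sigma^2t$, and bound the paths that leave $S$ by (\ref{CV}). This proves the upper bound. The same argument gives (\ref{upper}) without killing for $x'=x$, $y'=y$, $s\leq4t$ and $|\la|\leq CD/t$.

\head{Lower bound} now let $\La=\ka^{a'}D/t$ and $\eta=1+\theta+\La\nu^\gamma+\La^2\sqrt t+\La^4t$. Until the last line, the hidden exponents do not depend on $a'$. We take $a'$ so large that $\eta/\La^2$ is smaller than $t$ by a large power of $\ka$. For $t'\in[t/2,t]$ let $\la=(\phi(y)-\phi(x))/\sigma^2t'$, and define
\begin{gather*}
k_s(z)=e^{\la\cdot(\phi(z)-\phi(x))-\sigma^2|\la|^2s/2}p_s(x,z),\\
Y_u=\int_0^\infty e^{-\La^2|u-s|}k_s\,ds,\qquad f_u=\log Y_u .
\end{gather*}
Then $\partial_uY\geq-A_{-\la}Y$ and $|\partial_uf|\leq\La^2$. In particular $|\nabla f|\leq C$ on open edges.

Let $\varrho^2=\varrho_0^2+u$, with $\varrho_0=\ka^C\nu^\gamma+1/\La$. Let $\zeta_u$ be the probability density proportional to
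\[
\exp\big(-(1+|z-\phi(x)-\sigma^2\la u|^2/\varrho^2)^{1/2}\big),
\]
evaluated at $\phi$. Note that $\sum\zeta E\ls1/\varrho$. Let $G(u)$ be the average of $f_u$ over $\CC\setminus H$ with weights $n\zeta_u$. By (\ref{S2}) the total weight is $\bar n+o(1)$. We show that $G(t'/2)\geq-\ka^C\eta$.

{\it The initial value.} Up to the exponential factor, $Y_0$ is the Green function of $\mu-\LL$, where $\mu=\La^2+\sigma^2|\la|^2/2$. Suppose that $x\in H_i$. Let $h(z)=E^\o_z[e^{-\mu\tau}]$, with $\tau$ the exit time of $H_i$. Testing the equation of $h$ against $1/h-1$ gives $\EE(\log h,\log h)\leq C\mu|H_i|$. Cauchy--Schwarz along the exit path gives $-\log h(x)\ls\La\nu_i^\gamma$. So, whether or not $x\in H$, there is $x'\in\CC\setminus H$ within distance $\ls\nu$ of $x$ with $f_0(x')\geq-\ka^C\eta$.

Next, test the equation of the Green function against a squared cut-off divided by the Green function. This shows that the average of $a_e|\nabla f_0|^2$ on a ball of radius $s$ is $\ls\La^2+s^{-2}$. Summing over dyadic balls around $x'$, the $\zeta_0$-average of $|\tilde f_0-f_0(x')|$ is $\ls1+\La\varrho_0$. Hence $G(0)\geq-\ka^C\eta$.

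{\it The derivative.} Put $I=\sum\zeta a_e(\nabla_ef)^2$ and $f^\circ=\tilde f-G$. The Poincar\'e inequality for the weight $\zeta$ gives $\sum\zeta(f^\circ)^2\ls\varrho^2I$. Since $e^{\nabla f}\geq1+\nabla f+c(\nabla f)^2$, we have
\[
\langle\zeta,\partial_uf\rangle\geq-\langle\zeta,A_{-\la}1\rangle+\sum_{(z,z')\ {\rm open}}\zeta(z)e^{-\la\cdot(\phi(z')-\phi(z))}(f(z')-f(z))+cI .
\]
By (\ref{res}), the first term is $\ls\La^2/\varrho+\La^4$ in absolute value. Removing $H$ from the left side costs $\ls\La^2/\varrho$.

In the second term, combine the two orientations of each edge and apply (\ref{ibp}) with $b=\partial\zeta+2\la\zeta$ and $u=f^\circ$. The term equals $\langle\bar\LL_\la\zeta,f^\circ\rangle$, up to an error $\ls(\La\varrho^{-1/2}+\La^3)I^{1/2}$. Differentiating the weights in $G$ contributes $\langle\partial_u\zeta,f^\circ\rangle$, up to the same error. The transport terms cancel in $\partial_u\zeta+\bar\LL_\la\zeta$, and what remains contributes $\ls I^{1/2}/\varrho$. Therefore
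\[
G'\geq-\ka^C(\La^2/\varrho+\La^4+\varrho^{-2}).
\]
Integration gives $G(t'/2)\geq-\ka^C\eta$.

{\it Conclusion.} Repeat the argument from $y$ with $-\la$. The two weights coincide at time $t'/2$. Jensen's inequality and the semigroup property give
\[
\int_0^\infty e^{-\La^2|t'-s|/2}k_s(y)\,ds\geq e^{-\ka^C\eta}.
\]
By the upper bound, $\log k_s(y)\ls\eta$ for $s\leq4t$. For larger $s$ we use $p_s\leq1$. So there is $s$ with $|s-t'|\ls\eta/\La^2$ and $k_s(y)\geq e^{-\ka^C\eta}$. Choose $t'=t-\ka^C\eta/\La^2$, so that $s\leq t$. By (\ref{CV}),
\[
p_t(x,y)\geq p_s(x,y)p_{t-s}(y,y)\geq L^{-C}p_s(x,y).
\]
This is the lower bound, because $\eta\ls1+\theta$ once $a'$ is fixed.

\head{The bridge} we have $1+\theta\ls D^2/t$. So (\ref{CV}) and the lower bound confine the bridge to a ball $S$ of radius $\ls D$, with probability $1-\eps$. Let $\la=(y-x)/\sigma^2t$. Fix an integer time $s$ and a position at distance $w$ from the line at that time. Apply (\ref{upper}) with $\la+\la'$ before time $s$ and with $\la$ after it, where $\la'$ has norm $w/\sigma^2t$ and points along the deviation. The conditional probability of this position is at most $\exp(\ka^C(1+\theta)-cw^2/t)$. A union bound, together with the Poisson bound between integer times, completes the proof. \qed

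\subsection{Tilted semigroups and a modified chain}

For a speed $v$, let $\DD(v)$ be the union of the $H_i$ with $v\nu_i^\gamma\geq\ka^{-C_1}$, where $C_1$ is large. Let $Mr\leq R\leq\rho/L$ and $|\la|\leq C\sqrt L/R$. Let $\DD\supset\DD(|\la|/4)$ be a set with volume $\ls V$ and with $\ls L$ boundary edges. Define
\[
K_tv(x)=E^\o_x\big[e^{\la\cdot(X(t)-x)-\sigma^2|\la|^2t/2}\,v(X(t))\,;\ X\hbox{ avoids }\DD\hbox{ up to time }t\big].
\]
Its adjoint is obtained by changing the sign of $\la$. Let $\bar K_t=e^{t\bar\LL_\la}$ and $\|h\|_R=\sum_{j\leq d+5}R^j\|\partial^jh\|_{L^2(\R^d)}$. A {\it Gaussian mode} is a function $R^{-d/2}P(z)e^{-\alpha|z|^2}$ of $z=(x-x_0)/R$, where $c\leq\alpha\leq C$ and $P$ is affine with bounded coefficients.

\begin{lm}\label{tilt}
Let $\delta=L/R$ if $\DD=\emptyset$, and $\delta=(L/R)^{1/2}$ otherwise. For $0\leq t\leq4R^2$:

(i) $\|K_t\|\leq C$ and $\|K_th-\bar K_th\|\ls\delta\|h\|_R$.

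(ii) If $t\geq R^2$, then $\|K_tv-\bar K_t(nv/\bar n)\|\leq o(1)\|v\|$ as $T\to\infty$. Here $nv$ is seen as a measure carried by $\CC$.

(iii) For Gaussian modes $h,h'$, the quantity $s=|\langle h',K_th\rangle-\bar n\int h'\bar K_th|$ satisfies $s\ls L/R$. If $\DD=\emptyset$ and $R=\rho/L$, then
\[
s\leq\ell^C(1+|\la|^2R^2)/R+\ka^CL^2R^{-3/2}.
\]
\end{lm}

{\it Proof}: put $\La=|\la|+1/R$ and $\|v\|_1^2=\EE(v,v)+R^{-2}\|v\|^2$. We work with the killed semigroup $K^\phi_t$ of $-A_\la$. Passing from $x$ to $\phi$ in the weights and in $h$ produces errors that are pointwise at most $C\La\Phi h^*$. These are admissible in all three statements.

If $w$ vanishes on $\DD$, then (\ref{hull}) gives
\begin{equation}\label{absorb}
\La^2\sum_H|w|^2\ls\La^2\Big(V+\max_{H_i\not\subset\DD}\nu_i^{2\gamma}\Big)\EE(w,w)\ls(M^{-2}+\ka^{-2C_1})\EE(w,w).
\end{equation}
By Sobolev's inequality on three-dimensional slices, $\sum E_0|w|^2\ls\sqrt L\,\|w\|^{1/2}\EE(w,w)^{3/4}$. We insert these bounds in (\ref{davies}) and (\ref{S2}). The remaining multiples of $\|w\|^2$ are $\ls\La^4+(\La^2\sqrt L)^4$, which is much smaller than $R^{-2}$ since $R/L$ exceeds a power of $L$. Hence
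\begin{equation}\label{coercive}
\langle A_\la w,w\rangle\geq\tfrac12\EE(w,w)-R^{-2}\|w\|^2 .
\end{equation}
In particular $\|K_t\|\leq C$.

(i) Let $\|h\|_R=1$ and $h_t=\bar K_th$, so that $\sum(h_t^*)^2\leq C$ and $h_t^*\leq CR^{-d/2}$. By (\ref{res}) and (\ref{absorb}), for $v$ vanishing on $\DD$,
\[
|\Res(h_t,v)|\ls\big(\La^2+\La\sqrt VR^{-d/2}+\La^2\sqrt LR^{1-d/2}\big)\|v\|_1\ls LR^{-2}\|v\|_1 .
\]
Multiplying $h_t\circ\phi$ by $\1_{\DD^c}$ adds a sum over the boundary edges of $\DD$. On these edges $|v|\leq|\nabla_ev|$, so this sum is $\ls\sqrt LR^{-d/2}\|v\|_1$. Let $w_t=K_t^\phi(h\circ\phi)-\1_{\DD^c}h_t\circ\phi$. The energy estimate based on (\ref{coercive}) gives
\begin{equation}\label{energy}
\|w_t\|^2+\int_0^t\|w_u\|_1^2\,du\ls\delta^2 .
\end{equation}
As $|\DD|R^{-d}\ls\delta^2$, this proves (i).

(ii) Let $\|v\|=1$. By (\ref{coercive}), $\|K_u^\phi v\|_1\leq C/R$ for some $u\leq t/2$. Let $h$ be the extension of $K_u^\phi v$, mollified at scale $R/M$. By (\ref{hull}), $\|K^\phi_uv-h\|\ls1/M$, and $\|h\|_R\ls M^C$. By (i), $K_tv$ is within $\ka^C/M$ of $h_1=\bar K_{t-u}h$, and $\|h_1\|_R\ls1$.

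Put $h_2=h_1-\bar K_t(nv/\bar n)$, so that $\|h_2\|_R\ls1$. Then
\[
\|h_2\|^2=\langle K_tv,h_2\rangle-\langle\bar K_t(nv/\bar n),h_2\rangle+o(1).
\]
Both brackets equal $\langle v,\bar K_t^*h_2\rangle+o(1)$, the first by (i) for the adjoint and the second by (\ref{S2}).

(iii) By Duhamel's formula, $\langle h'\circ\phi,w_t\rangle$ is the time integral of the residual tested against the adjoint solution. Replace that solution by its approximation from (i). By (\ref{energy}), this costs $\ls\delta^2$. Now (\ref{res}) applies with a test function defined on the lattice. With (\ref{S2}) for the final inner product, it gives
\[
s\leq C\La^2R^2\sup_\zeta\sum\zeta\,\Phi^{10}\,(R^{-1}+E)+\ka^C\delta^2,
\]
where $\zeta$ ranges over Gaussian densities of width comparable to $R$. Killing adds terms that are $\ls LR^{2-d}+\La^2VR^{2-d}\ls L/R$. Finally $\sum\zeta E\ls\sqrt LR^{-d/2}+VR^{-d}$, and $\sum\zeta\Phi^{10}\leq\ell^C$ when $R=\rho/L$. \qed

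\head{The modified chain} choose powers of two
\[
\tau_0\asymp M^{10}r^2,\qquad\tau_1\asymp L^{2C_2},
\]
where $C_2\geq6$ is so large that $S_x\leq\tau_1$ for all $x\in\CC$ with $|x|\leq2T$. Here $\ka$ and $M$ refer to $\rho=L\sqrt{\tau_1}$, so they are powers of $\ell$. Apply Lemma \ref{structure} to the cubes of side $\rho$ centered on a grid of mesh $\rho/10$. From now on, at this scale, $\DD(v)$ is the union and $\nu$ is the sum of the corresponding objects. Only a bounded number of them matter near any point.

For $x,y\in\CC$, let $p^\flat(x,y)$ be the part of $p_{\tau_0}(x,y)$ coming from the paths that avoid $\DD(|y-x|/\sigma^2\tau_0)$. Thus a step may not visit a defect that is large in view of its own speed. Set
\[
q(x,y)=p^\flat(x,y)+e^{-\eta_0}\Gamma_{\tau_0}(y-x)
\]
if $|y-x|\leq C_3\sqrt{\tau_0L}$, with $C_3$ large, and $q(x,y)=0$ otherwise. We take $\eta_0\ls1$ so large that the second term is $\eps\,p_{\tau_0}(x,y)$ whenever $\theta\leq1$ in Lemma \ref{rough}. The bound $\|K_t\|\leq C$, with $\la=(y-x)/\sigma^2\tau_0$, shows that in this range
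\begin{equation}\label{qbounds}
e^{-\eta_0}\Gamma_{\tau_0}(y-x)\leq q(x,y)\leq L^C\Gamma_{\tau_0}(y-x).
\end{equation}

\begin{lm}\label{chain}
For $\tau_0\leq R^2\leq\tau_1$ and $t\in\tau_0\N$, the tilted iterates of $q$ satisfy (i)--(iii) of Lemma \ref{tilt}, with $\delta=(L/R)^{1/2}$.
\end{lm}

{\it Proof}: let $K^-$ be killed on all the $H_i$, and $K^+$ on $\DD(|\la|/4)$. Up to the negligible truncation, the tilted kernel $q$ is at least $K^-_{\tau_0}$. It is at most $K^+_{\tau_0}$ plus a positive operator of norm $\eps$. Indeed, if $\DD(|\la|/4)$ is not empty, then $|\la|\gtrsim1/r$. The steps of speed less than $|\la|/4$ then have weight at most $e^{-\sigma^2|\la|^2\tau_0/4}=\eps$, and all other steps of $p^\flat$ avoid $\DD(|\la|/4)$.

These bounds persist for $L^C$ iterations. Both $K^+$ and $K^-$ satisfy (i)--(iii). We conclude by positivity, after dominating $|h|$ and $|h'|$ by positive functions of the same kind. \qed

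\subsection{Posterior means and localization}

Let $Z$ be a process observed at finitely many times $t_k$ through
\[
y_k=\pi_kZ(t_k)+W_k(\pi_k),
\]
where the $W_k$ are independent Brownian motions and the $\pi_k\geq0$ are {\it precisions}. Let $\mathbf K$ be the precision matrix of $\sigma B$ at these times. The posterior mean of $\sigma B$, given the same data, would be
\[
m(y)=\mathbf Gy,\qquad\mathbf G=(\mathbf K+\pi)^{-1}.
\]
The {\it discrepancy} is $e=E[Z\mid y]-m(y)$.

Let the precisions increase, piecewise linearly, with a parameter $u$. Then $dy=\dot\pi\,E[Z\mid y]\,du+d\widetilde W$, where the innovation $\widetilde W$ has the law of the noise and is independent of the initial data $y^0$. Couple $y^0$ with the initial data $y'^{\,0}$ of $\sigma B$, using extra independent randomness, and solve
\[
dy'=\dot\pi\,m(y')\,du+d\widetilde W .
\]
Then $y'$ has the law of the observations of $\sigma B$, and we sample $\sigma B$ given $y'$. Since $\dot{\mathbf G}=-\mathbf G\dot\pi\mathbf G$,
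\begin{equation}\label{local}
m(y)-m(y')=m(y^0)-m(y'^{\,0})+\int\mathbf G\,\dot\pi\,e\;du .
\end{equation}

We say that the observations have {\it scale} $R$ if the spacings lie in $[R^2,4R^2]$, all $\pi_k\leq C/R^2$, and one of any two consecutive precisions is at least $c/R^2$. The matrix $\mathbf G$ is then the Green function of a uniformly killed walk, so that
\begin{equation}\label{green}
0\leq\mathbf G_{kk'}\leq CR^2\vartheta^{|k-k'|}.
\end{equation}
Put $\la_k=(m_{k+1}-m_k)/\sigma^2(t_{k+1}-t_k)$. In our applications the increments of $Z$ are at most $CR\sqrt L$ outside a negligible event. By (\ref{green}), we then have $|\la_k|\leq C\sqrt L/R$ outside a negligible event.

\begin{lm}\label{post}
Suppose that the observations have scale $R$, and that the transition kernels of $Z$ satisfy (i)--(iii) of Lemma \ref{tilt}. Let $s_k$ be the bound in (iii) for $\la=\la_k$. Assume one of the following.

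(a) These conditions hold at all times, both ends are free, the initial weight is $n$, and both extreme precisions are at least $c/R^2$.

(b) These conditions hold on a window that extends between $N$ and $3N$ steps on each side of $t_0$, where $L\ell\leq N\leq L^C$, and $Z$ is Markov at the ends of the window.

Then, outside a negligible event,
\[
|e_0|\leq CR\sum_k\vartheta^{|k|}s_k+\ka^CR\delta^2+1 .
\]
The same holds if the law of $Z$ in the window, given its ends, is changed by a density $1+\eps$ and $R\leq L^C$.
\end{lm}

{\it Proof}: the equation for $m$ reads $\la_k-\la_{k-1}=\pi_km_k-y_k$. Hence the likelihood of a path $(x_k)$ is proportional to
\[
\prod_ke^{\la_k\cdot(x_{k+1}-x_k)}\mu_k(x_k),\qquad\mu_k(x)=e^{-\pi_k|x-m_k|^2/2}.
\]
The posterior law is thus described by the operators $T_k=\mu_k^{1/2}K^{(k)}\mu_{k+1}^{1/2}$, where $K^{(k)}$ has tilt $\la_k$.

In the variables $z=(x-m_k)/R$, the Brownian operators $\bar T_k$ are centered Gaussian kernels. We rescale $T_k$ and $\bar T_k$ by the same bounded constants. There are then centered Gaussian modes $u_k,f_k$ with
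\[
\bar T_ku_{k+1}=u_k,\qquad\bar T_k^*f_k=f_{k+1},\qquad\bar n\int f_ku_k=1 .
\]
A Gaussian integration gives $\bar T_k^*(zf_k)=\vartheta_kzf_{k+1}$ with $0\leq\vartheta_k\leq\vartheta$, and similarly for $zu_k$. It also shows that a product of $j$ consecutive $\bar T$'s has kernel $u_k\otimes f_{k+j}$, up to $O(\vartheta^j)$ times a Gaussian. By (i) and (ii), for a fixed large $j$, the operator $T_k\cdots T_{k+j-1}$ is within a small constant of $u_k\otimes f_{k+j}$ in norm.

Start from $u$ at the right end, and define $U_k$ proportional to $T_kU_{k+1}$, with $\langle f_k,U_k-u_k\rangle=0$. Over $j$ steps, $\|U_k-u_k\|$ is multiplied by a small constant and increased by $\ls\delta$. So $\|U_k-u_k\|\ls\delta$, and the normalizing factors are $1+O(\ka^C\delta)$. Define $F_k$ in the same way from the left.

In case (a), the posterior law of $Z(t_0)$ is proportional to $nF_0U_0$. Let $b_k=\langle zf_k,U_k\rangle$. Using (i) for $zf_k$,
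\[
\langle zf_k,T_kU_{k+1}\rangle=\langle zf_k,T_ku_{k+1}\rangle+\vartheta_k\big(b_{k+1}-\langle zf_{k+1},u_{k+1}\rangle\big)+O(\ka^C\delta^2).
\]
The Gaussian counterparts of the two brackets on the right vanish by symmetry. So (iii) gives
\[
|b_k|\leq\vartheta|b_{k+1}|+C(s_k+s_{k+1})+\ka^C\delta^2 .
\]
The same argument applies to $\langle F_k,zu_k\rangle$. We conclude from
\[
\langle F_0,zU_0\rangle=b_0+\langle F_0,zu_0\rangle-\langle f_0,zu_0\rangle+O(\ka^C\delta^2).
\]

In case (b), condition also on the two end positions, for both processes. This changes $m_k$ by $O(R\sqrt L\,\vartheta^i)$ at $i$ steps from the nearer end. The boundary vectors are now point masses. Decompose the right one into a multiple of $U$ and a vector orthogonal to $F$, and the left one symmetrically. The operators preserve this orthogonality and contract the orthogonal parts. So the unnormalized posterior law is a multiple of $nF_0U_0$, plus a signed measure of total variation at most $e^{-cN}$.

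The total mass of this unnormalized law is, up to a factor comparable to $R^{-d}$, a likelihood ratio. It is the density of the data and of the right end for $Z$, given the left end, divided by the same density for $\sigma B$. Under the law of $Z$, this ratio is less than $e^{-cN/2}$ with probability at most $Ce^{-cN/2}$. So the remainder is negligible.

Finally, a density $1+\eps$ changes the posterior mean by $O(\eps R\sqrt L)$. \qed

\begin{lm}\label{last}
Let $Z$ have kernel $q$, up to a density $1+\eps$ as above. Suppose that it is observed at all multiples of $\tau_0$, with precisions in $[c/\tau_0,C]$. Then $|e_k|\ls M^5r$ outside a negligible event.
\end{lm}

{\it Proof}: condition on all the other positions. By (\ref{qbounds}), the law of $Z(t_k)$ on $\CC$ is within a factor $\exp(\ka^C)$ of the Brownian conditional density, which has width $O(\sqrt{\tau_0})$. There is a point of $\CC$ within distance $\ls L$ of the center of that density. So the two conditional means differ by $\ls\sqrt{\tau_0}+L$. Taking the expectation given $y$,
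\[
|e_k|\leq\vartheta\max(|e_{k-1}|,|e_{k+1}|)+\ka^CM^5r .
\]
The claim follows by iteration. \qed

\subsection{Moving the fast passages}

Fix $x,y\in\CC$ with $|x|\leq T$ and $|y-x|\leq C\sqrt{\tau_1L}$. We consider three unnormalized measures on paths from $x$ to $y$ over $[0,\tau_1]$:
\begin{itemize}
\item $\bp$, the bridge of $X$, with mass $p_{\tau_1}(x,y)$;
\item $\bq$, the chain with kernel $q$, interpolated by independent Brownian bridges;
\item $\bb$, the Brownian bridge, with mass $\Gamma_{\tau_1}(y-x)$.
\end{itemize}
All Brownian bridges have diffusivity $\sigma^2$. We write $\alpha\preceq\beta$ if all but a negligible part of $\alpha$ can be transported to a measure that is at most $\beta$, each path being moved by $\ls M^8r$ in the uniform norm.

\begin{prop}\label{move}
We have $\bp\preceq\tilde\bq$ for a measure $\tilde\bq$ that has the same mass as $\bp$ and has density $1+\eps$ with respect to $\bq$.
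\end{prop}

For a path $b$ and a dyadic interval $I\subset[0,\tau_1]$ with $|I|\geq V$, let $b_I$ be the value of $b$ at the midpoint of $I$ minus the mean of its values at the ends. Call $I$ {\it large} if
\[
|b_I|\geq M^7r\max(1,|I|/\tau_0),
\]
and put
\[
\GG(b)=\sum_{I\ {\rm large}}\frac{r|b_I|}{|I|}\,.
\]
Define $\GG^*$ in the same way, with the threshold halved. Each term of these sums is at least $cM^{-3}$. Each interval that contributes satisfies $|b_I|^2/|I|\geq cM^4$.

Call $b$ {\it admissible} if it has two properties. Its oscillation on each such $I$ is at most $C\sqrt{|I|L}$, and the sum of $|b_I|^2/|I|$ over the intervals contributing to $\GG^*$ is at most $CL$. The other paths are negligible for all three measures. To see this, use Gaussian upper bounds with polynomial prefactors, given by (\ref{CV}) for $\bp$ and by the bounded tilted norms for $\bq$. Specifying $j$ contributing intervals, and the positions at the ends and midpoints of these intervals and their ancestors, costs a factor $e^{C\ell^2j}$. This is absorbed by $e^{-cM^4j}$.

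We consider only admissible paths. For them $\GG^*\leq CL/M^7$. Hence the weights $\exp(\ka^CM^5\GG^*)$ used below are at most $T$, and they keep negligible measures negligible.

The following three lemmas compare $\bq$ with $\bb$, compare $\bp$ with $\bq$, and show that the cost of these comparisons can be recovered.

\begin{lm}\label{qb}
We have $\bq\preceq L^C\bb$ and $\exp(-\ka^CM^5(\GG^*+M^{-3}))\,\bb\preceq\bq$. In both cases the paths are moved by $\ls M^5r$.
\end{lm}

{\it Proof}: free the two ends, and observe them with precision $1/\tau_1$. Choose the data so that $m(0)=x$ and $m(\tau_1)=y$. Let $\bq^*$ and $\bb^*$ be the resulting weighted measures. Their masses are comparable, by Lemma \ref{chain}.

For $\tau=\tau_1/2,\tau_1/4,\dots,\tau_0$ in turn, add the precision $1/\tau$ at all multiples of $\tau$. Then double all precisions repeatedly, until they are of order $1$. There are $O(\ell)$ stages. In each of them $|e|\ls M^5r$, by Lemmas \ref{chain}, \ref{post}(a) and \ref{last}, and the rows of $\mathbf G\dot\pi$ have bounded sums. At the end, each chain is within $C\sqrt L$ of its own $m$. By (\ref{local}), the normalized measures can be coupled within distance $\ls M^5r$, using the same interpolating bridges. Thus $\bq^*\preceq C\bb^*$ and $\bb^*\preceq C\bq^*$.

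The end weights vary by a bounded factor over distances $\ls M^5r$. Restrict $\bq^*$ to the paths with ends $x,y$, and correct the ends of the Brownian path by an affine function. This proves the first claim.

In the other direction, we obtain paths of the $q$-chain with ends $x',y'$ within distance $\ls M^5r$ of $x,y$. Replace the first step $(x',z)$ by $(x,z)$. By (\ref{qbounds}), the logarithm of the cost is $\ls1+M^5r|z-x|/\tau_0$. Now the slopes of a path on the two halves of $I$ differ from its slope on $I$ by $\pm2b_I/|I|$. Summing over ancestors gives $|z-x|/\tau_0\ls(\GG^*+M^{-3})/r$, where $\GG^*$ refers to the Brownian path. The last step is treated in the same way. \qed

\begin{lm}\label{pq}
We have $e^{-\ka^CM^3\GG}\bp\preceq C\bq$ and $e^{-\ka^CM^3\GG}\bq\preceq C\bp$. In the first transport, the coefficients of the large intervals change by $O(1)$.
\end{lm}

{\it Proof}: for a dyadic interval $J$ with $|J|\leq\tau_0$, let $D_J$ and $\theta_J$ be given by (\ref{theta}), with the values of $b$ at the ends of $J$ and $t=|J|$. Call $J$ {\it long} if the increment of $b$ over $J$ has norm at least $M^8r$. We first show that every long interval has a large strict ancestor, and that
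\begin{equation}\label{budget}
\sum_{J\ {\rm long}}\theta_J\ls M\GG(b).
\end{equation}

Let $v_J$ be the slope of $b$ on a long interval $J$. It is much larger than the slope on $[0,\tau_1]$, and $J$ has $O(\ell)$ ancestors. So some strict ancestor $I$ satisfies $|b_I|/|I|\geq|v_J|/\ell^2$, and such an $I$ is large. Assign $J$ to the smallest such $I$.

Let $v$ be the slope on the half of $I$ that contains $J$. All intervals between $J$ and this half have slope $v+O(|v|/\ell)$, and so do their siblings inside the half. The gap between two intervals of equal length assigned to this half is a union of such siblings. So their positions along $v$ are separated by at least $c|v|$ times their distance in time. Since $D_J\asymp|v||J|$, the corresponding balls in (\ref{theta}) overlap $O(M)$ times. Their total mass is therefore $\ls ML$, and each has mass $\ls L$. The sum of their $\theta_J$ is thus
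\[
\ls M|v|L^\gamma+|v|^3|I|\ls Mr|v|\ls Mr|b_I|/|I| ,
\]
where we used admissibility. Summing over $I$, over its two halves and over the $O(\ell)$ lengths gives (\ref{budget}).

Next we attach a partition to $b$. Start with the intervals of length $\tau_0$, which we call {\it steps}. Bisect an interval $J$ whenever it contains a large interval or $\theta_J|J|\geq M^{16}r^2$. By admissibility this stops at lengths greater than $V$. A piece is {\it ordinary} if it is a whole step with $\theta_J\leq1/M$. We claim that
\begin{equation}\label{pieces}
\sum_{\hbox{\scriptsize pieces that are not ordinary}}(1+\theta_J)\ls M^3\GG(b).
\end{equation}

Recall that $\theta_J\ls rD_J/|J|$. So a step with $\theta_J>1/M$ is long, and so is an interval bisected by the second rule. Thus (\ref{budget}) takes care of the whole steps, and of the terms $\theta_J$ of the long pieces. What remains is $\ls M^{10}r^2/|J|$ for each piece $J$ with a bisected parent. If the parent was bisected by the second rule, this is bounded by its $\theta$. Otherwise the parent contains a large $I$, and the bound is $\ls M^3r|b_I|/|I|$. Each $I$ is used $O(\ell)$ times. This proves (\ref{pieces}).

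Consider a step with $\theta_J\leq1/M$. Its ball in (\ref{theta}) does not meet the set that the step must avoid. So Lemma \ref{rough} gives $q=(1+\eps)p_{\tau_0}$ for this step. Moreover, with probability $1-\eps$, both bridges stay within distance $\ls M^5r$ of the straight line.

To go from $\bp$ to $\bq$, keep the positions at the ends of the steps, and spread the other partition points over unit cubes. On each piece, insert a Brownian bridge conditioned to stay within $\ka\sqrt{|J|}$ of the straight line. A piece contains no large interval, so the path moves by $\ls M^7r$. The ordinary pieces cost a factor $1+\eps$ in total. By Lemma \ref{rough} and (\ref{qbounds}), each other piece costs at most $\exp(\ka^C(1+\theta_J))$.

To go from $\bq$ to $\bp$, move each partition point to a nearest point of $\CC$. The distance is $\ls1+\nu_i$ in $H_i$ and $\ls1$ elsewhere. So the logarithms of the adjacent Gaussian factors change by $\ls1+\theta_J$, and each point of $\CC$ receives a volume at most $L^C$. On each piece, insert a bridge of $X$ conditioned on the event of Lemma \ref{rough}. As $\theta_J|J|<M^{16}r^2$, the path moves by $\ls M^8r$. The costs are the same as before.

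In both directions, there are at most $L^{Cj}$ partitions with $j$ pieces that are not ordinary. So, after increasing $C$, (\ref{pieces}) allows us to sum over the partitions. \qed

\begin{lm}\label{gain}
Let $\Psi$ reduce by $M^6r$ the norm of each coefficient $b_I$ that contributes to $\GG^*$. Then $\Psi$ moves paths by $\ls M^6r$ and does not increase $\GG^*$. It maps $\exp(\ka^CM^5\GG^*)\1_{\GG^*>0}\,\bb$ to a measure that is at most $\eps\,\bb$.
\end{lm}

{\it Proof}: under $\bb$, the $b_I$ are independent centered Gaussian vectors with covariance $\sigma^2|I|\,{\rm Id}/4$. Reducing one of them has a bounded Jacobian, and multiplies its density by at least $\exp(cM^6r|b_I|/|I|)$. After paying the weight, a factor at least $e^{cM^3}$ is left. Sum over the non-empty sets of reduced coefficients. The image has density at most $(1+Ce^{-cM^3})^{L^C}-1=\eps$. \qed

\head{Proof of Proposition \ref{move}} write $\bp=\bp^0+\bp^1$ and $\bq=\bq^0+\bq^1$, according to whether $\GG=0$ or $\GG>0$. We first show that
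\begin{equation}\label{two}
\bp^1\preceq\eps\,\bq,\qquad\bq^1\preceq\eps\,\bp .
\end{equation}
Transport $\bp^1$ or $\bq^1$ to a Brownian path $b$, using Lemmas \ref{pq} and \ref{qb}. The coefficients of the large intervals change by $\ls M^5r$, so $\GG^*(b)\geq cM^{-3}$. Apply $\Psi$, and transport back to $\bq$ or to $\bp$ by the same two lemmas. The product of all the costs is at most $\exp(\ka^CM^5\GG^*(b))$. So (\ref{two}) follows from Lemma \ref{gain}.

If no interval of length greater than $\tau_0$ is large, then no step is long, and all steps have $\theta_J\leq1/M$. By the remark on such steps in the proof of Lemma \ref{pq}, the marginals of $\bp^0$ and $\bq^0$ at the multiples of $\tau_0$ agree up to a factor $1+\eps$.

We now build the transport in three parts. By (\ref{two}), some $\bp'\leq\eps\,\bp$ can be transported onto $\bq^1$. The part of $\bp-\bp'$ on $\{\GG=0\}$ is transported onto $(1+\eps)\bq^0$, by keeping the ends of the steps and resampling their interiors. The rest is transported into $\eps\,\bq$, again by (\ref{two}). The total image has density $1+\eps$ with respect to $\bq$, up to a negligible measure. The mass of $\bq$ is at least $T^{-C}$ by Lemma \ref{qb}, so this last error is removed by normalization. \qed

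\subsection{Construction of the coupling}

\head{The modified process} cut each interval $[T,2T]$ into windows of length $\tau_1$. In each window, keep the ends of $X$ and apply the transport of Proposition \ref{move}. We obtain a process $Z$ whose bridges have density $1+\eps$ with respect to $\bq$. Outside a negligible event, $|Z-X|\leq\ell^Cr$ on $[T,2T]$.

The multiples of $\tau_0$ in $[T,2T]$ will be called {\it chain times}. On a bounded initial interval, where our estimates may fail, we put $Z=X$ and $\tau_0=1$.

It suffices to couple $Z$ and $\sigma B$ at the chain times. Indeed, given $Z$ at these times, its fluctuations around the linear interpolation in a window have density $1+\eps$ with respect to independent Brownian bridges. Apply the Gaussian isoperimetric inequality to a set or to its complement. It shows that the probability of any set of fluctuations is at most the Gaussian probability of its neighborhood of radius $\eps\sqrt{\tau_0}$. By Strassen's coupling theorem, the fluctuations can be coupled within this distance to exact bridges. We use these bridges to interpolate $\sigma B$.

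For each $j$ and each $t\in2^j\N$ at which $\tau_0\leq2^j$, we introduce an independent observation of $Z(t)$ with precision $2^{-j}$, said to be of {\it level} $j$. It is {\it coarse} if $t\leq2^{j(1+\alpha)}$, where $\alpha=1/(4d)$.

\head{The coarse observations} they occur at times $t_k$ with spacings $\tau\asymp t_k^{1/(1+\alpha)}$ and with total precisions of order $1/\tau$. For large $k$ we have $Z(t_k)=X(t_k)$. We claim that they can be coupled with those of $\sigma B$ so that all but finitely many agree.

Let $h$ satisfy $\|\partial^ih\|_\infty\leq C_i\tau^{-i/2}$, and put $u=\tau^{1-1/d}$. Apply Lemma \ref{tilt}(i), with $\la=0$ and $R^2=\tau$, over the time $\tau-u$. Pair the result with $p_u(x,\cdot)$, whose norm is at most $Cu^{-d/4}$ by (\ref{Barlow}). For $x\in\CC$ with $|x|\leq t_k$, we get
\[
\big|E^\o_x[h(X(\tau))]-E[h(x+\sigma B(\tau))]\big|\leq L^C\big(\tau^{-1/4}+\tau^{-1/(2d)}\big)\leq\tau^{-1/(3d)}.
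\]
By the choice of $\alpha$, these bounds are summable in $k$.

Now consider the process that follows $X$ until $t_k$ and has Brownian increments afterwards. For a bounded function of the observations, the step from $k$ to $k+1$ involves a function $h$ of the above kind. Hence the law of the observations of this process tends, in total variation, to the law of the observations of $X$. For fixed $k$, the laws of its distant observations and of those of $\sigma B$ become close in total variation. So the same is true for $X$ and $\sigma B$. Goldstein's maximal coupling theorem \cite{Go} gives the claim.

\head{The other observations} fix a finite horizon much larger than $T$. Starting from the coarse data, add the remaining observations level by level, with $j$ decreasing. Then double the precisions until they are of order $1$. We estimate (\ref{local}) at a chain time $t\in[T,2T]$.

By the maximum principle, the initial term is bounded by a finite random variable that depends neither on $t$ nor on the horizon. The times $s\notin[T/2,4T]$ contribute a negligible amount. Indeed, the coarse observations alone give $\mathbf G(t,s)\leq C\exp(-(s\vee t)^c)$, while the moments of $e(s)$ grow polynomially.

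Near the remaining times, while level $j$ is being added, the observations have scale $R=2^{j/2}$. There are three ranges.

In the $O(\ell)$ doubling stages, Lemma \ref{last} gives $|e|\leq\ell^Cr$.

At the $O(\ell)$ levels with $2^j\leq C\tau_1$, Lemmas \ref{chain} and \ref{post}(b) give $|e|\leq\ell^CL$. Here we take the ends of the window at multiples of $\tau_1$.

At the higher levels we observe $X$ itself. Take $\rho=RL$, and note that $\DD(|\la|/4)$ is empty. Lemmas \ref{tilt} and \ref{post}(b) give
\[
|e_0|\leq\ell^C\sum_k\vartheta^{|k|}(1+R^2|\la_k|^2)+(\log R)^CL^2R^{-1/2}.
\]
The sum of the last terms over these levels is bounded. There are $O(L)$ levels. Express $\la_k$ through $y$ and use (\ref{green}). Their total contribution to (\ref{local}) is then at most $\ell^C(L+\Sigma)$, where
\[
\Sigma=\sum_j\sum_{s\in2^j\N}\vartheta^{|s-t|/2^j}\Big(2^{-j}|X(s)-X(t)|^2+N_{j,s}^2\Big).
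\]
Here $j$ runs over these levels and the coarse ones present near $t$, and $2^{-j/2}N_{j,s}$ is the supremum of the noise in the observation $(j,s)$.

We check that $\Sigma\leq CL$ outside a negligible event. The $N_{j,s}$ are independent with Gaussian tails, and their weights are bounded, with sum $O(L)$. For the walk, consider its oscillations on the disjoint intervals $t\pm[2^i,2^{i+1}]$ with $\tau_1\leq2^i\leq T/4$, and on $[t-\tau_1,t+\tau_1]$. Divide each by the square root of the length of its interval. By (\ref{Barlow}) and the strong Markov property, these ratios have conditional Gaussian tails up to height $L$. So the sum of their squares is at most $CL$ outside a negligible event. By Cauchy--Schwarz, a constant multiple of this sum bounds the walk's part of $\Sigma$.

\head{Conclusion} after the last stage, $Z$ and $\sigma B$ are within $C\sqrt L$ of $m(y)$ and $m(y')$ at the chain times. Take a union bound over $t\in[T,2T]$. Outside an event of probability $O(T^{-1})$, we have $|X-\sigma B|\leq\ell^Cr$ on $[T,2T]$, up to the initial term. Summing over dyadic $T$, the supremum up to the horizon of
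\[
\frac{|X(t)-\sigma B(t)|}{(\log(t+10))^\gamma\,(\log\log(t+10))^C}
\]
is tight as the horizon grows. The marginal laws are fixed, so the couplings have a weak limit point. Under this limit the supremum over all $t\geq0$ is almost surely finite. Increasing $C$ proves part (a). \qed

\subsection{Traps and the lower bound}

Let $k=\lfloor c_1\log T\rfloor$ with $c_1$ small, and let $k'=\lceil k^{1/(d-1)}\rceil$. We work under the joint law of $\o$ and $X$. Let $h\leq T^{1/3}$ be a multiple of $3k$, and let $z$ be the position of the walk when $|X\cdot e_1|$ first equals $h$. By symmetry, suppose that $z\cdot e_1=h$. The edges contained in $\{x\cdot e_1\geq h\}$ have not been examined yet.

We ask for a straight open corridor of length $k$ from $z$ in the direction $e_1$, leading into a cube of side $k'$. All other edges leaving the corridor or the cube, except those at $z$, must be closed. The edges in the outer layer of the cube must be open, and at least $ck'^d$ points of the cube must be connected to this layer. The last requirement has probability bounded below, since the mean number of such points is at least $Q[0\in\CC]\,k'^d$. By the Harris inequality, the whole event has probability at least $e^{-Ck}$.

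Consider the walk in this trap, killed at $z$. A test function that is linear along the corridor and constant in the cube shows that its principal eigenvalue is at most $C/(kk'^d)$. From a maximum point of the eigenfunction, the walk therefore survives for the time
\[
t_*=k^2k'^d\asymp k^{2\gamma+1}
\]
with probability at least $e^{-Ck}$. From $z$, it reaches that point before returning to $z$ with probability at least $k^{-C}$, because the effective resistance between the two points is at most the volume of the trap.

Hence, given the past, each $h$ produces with probability at least $e^{-Ck}\geq T^{-1/10}$ a time interval of length $t_*$ on which $X$ oscillates by at most $Ck$. The probability that all these levels are reached and that none of them produces such an interval is at most $\exp(-T^{1/5})$. On $\{0\in\CC\}$, by (\ref{Barlow}), the levels are all reached before time $T/2$, except with quenched probability $O(T^{-1/6})$. By Borel--Cantelli, almost surely, for all large dyadic $T$, such an interval exists in $[0,T]$.

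On the other hand, $\sigma B$ oscillates by less than $c_2k^\gamma$ on a given interval of length $t_*/2$ with probability at most $C\exp(-ck/c_2^2)$. For $c_2$ small this is at most $T^{-3}$. So, almost surely, for all large dyadic $T$, the oscillation of $\sigma B$ is at least $c_2k^\gamma$ on every interval of length $t_*$ in $[0,T]$.

These two statements concern only the marginal laws, so they hold under any coupling. They give
\[
\sup_{s\leq T}|X(s)-\sigma B(s)|\geq\tfrac12(c_2k^\gamma-Ck).
\]
Since $\gamma>1$, part (b) follows. \qed

\end{document}
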